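\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Zg}{\mathcal{Z}(\mathfrak{g})}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the automatic continuation of eigenfunctions into the cusps of $SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
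\maketitle

\begin{abstract}
A Laplace eigenfunction on the upper half plane can have singularities, or grow arbitrarily fast, high in a cusp of $SL(2,\Z)$. We prove a Hartogs theorem which excludes this behavior on $SL(n,\R)/SO(n,\R)$ for $n\ge 3$. Every joint eigenfunction of the invariant differential operators that is defined only on a fixed thick part of this space extends to all of it. Its values in the cusps are polynomially controlled by its values on the thick part. No automorphy, growth condition, or restriction on the eigenvalue is assumed, and all $K$-types are allowed. Eigenfunctions defined outside a single horoball also extend.

Miller and Trinh ruled out growing Whittaker functions in exponentially bounded automorphic eigenfunctions for $SL(3,\Z)$ with generic eigenvalue. Their theorem, and the Miatello-Wallach conjecture for finite index subgroups of $SL(n,\Z)$, follow from the special case of invariant, globally defined functions. For invariant functions we further show that $K$-finiteness is unnecessary. An example shows that automorphy and $K$-finiteness cannot both be dropped.
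\end{abstract}

\section{Introduction}\label{sec:intro}

Let $j$ be the modular invariant and let $z_0$ be a point of large imaginary part. The functions
\begin{equation}\label{examples}
 j(z)\,,\qquad \frac{1}{j(z)-j(z_0)}\,,\qquad \frac{1}{z-z_0}
\end{equation}
are harmonic and bounded on the part of the upper half plane that lies over a fixed compact piece of the modular surface. Yet the first grows exponentially in the cusp, and the other two have poles there. Thus for $SL(2)$ the behavior of an eigenfunction in the cusps must be prescribed separately, as it is in the definition of an automorphic form.

For holomorphic Hilbert and Siegel modular forms the growth condition is redundant, by the G\"otzky-Koecher principle \cite{Gotzky,Koecher}. Miatello and Wallach \cite[p.~415]{MW} conjectured that it is likewise redundant for nonholomorphic forms on irreducible quotients of higher rank, and proved this for products of hyperbolic spaces. The closest work to ours is that of Miller and Trinh \cite{MT} on joint eigenfunctions $F$ on $SL(3,\Z)\backslash SL(3,\R)/SO(3,\R)$ whose Satake parameters satisfy $\lambda_i-\lambda_j\notin2\Z$ for $i\ne j$. Their main theorem states that if $F$ obeys an exponential bound, then each of its Fourier-Whittaker coefficients has moderate growth. They obtain the moderate growth of $F$ itself when the terms of its Fourier expansions are bounded. The general statement is still recorded as a conjecture in \cite[\S7.3]{GK}.

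The arguments of \cite{Gotzky,Koecher,MW,MT} rest on Fourier expansions, and hence on automorphy. The purpose of this paper is to show that for $SL(n)$, $n\ge3$, the differential equations alone exclude all three kinds of behavior in (\ref{examples}).

Let $G=SL(n,\R)$, $K=SO(n,\R)$, $\Gamma=SL(n,\Z)$, and $X=G/K$, with base point $o$ and invariant distance $d$. We identify subsets of $X$ with right $K$-invariant subsets of $G$. Let $\Zg$ be the ring of bi-invariant differential operators on $G$. For $U\subset X$ open, put
\[
 \cA(U)\ =\ \{\text{smooth, right $K$-finite, $\Zg$-finite functions on }U\subset G\}.
\]
This space contains the joint eigenfunctions on $U\subset X$, and no left invariance is imposed on its members. A {\em type} for $F\in\cA(U)$ is an ideal of finite codimension in $\Zg$ annihilating $F$, together with a finite set containing the $K$-types of $F$. We write $|F|(gK)=\max_{k\in K}|F(gk)|$. We say $F$ has {\em moderate growth} on a set if $|F|(x)\le Ce^{Cd(o,x)}$ there for some $C$; equivalently, $F(g)$ is bounded by a polynomial in $\|g\|$.

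Our first result concerns a single horoball (see Section~\ref{sec:equations}). Its center can be any point at infinity, regular or singular.

\begin{thm}\label{thm:horoball}
Let $n\ge3$ and let $U$ be the complement of a closed horoball in $X$. Then every $F\in\cA(U)$ extends uniquely to an element of $\cA(X)$.
\end{thm}

To treat all the cusps of $\Gamma$ at once, let $\varphi(gK)$ be the Euclidean norm of the vector of Harder-Narasimhan slopes of the lattice $\Z^ng$ (see Section~\ref{sec:main}). This $\Gamma$-invariant function measures depth in the cusps: when it is large, it is comparable to $-\log$ of the length of the shortest nonzero vector in $\Z^ng$. The {\em thick parts}
\[
 X_T\ =\ \{x\in X\mid \varphi(x)<T\}
\]
exhaust $X$ and are relatively compact modulo $\Gamma$. The following is our main theorem.

\begin{thm}\label{thm:main}
Let $n\ge3$. There are constants $T_0,c>0$, depending only on $n$, such that for $T>T_0$ every $F\in\cA(X_T)$ extends uniquely to an element of $\cA(X)$. The extension satisfies
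\begin{equation}\label{mainbound}
 |F|(x)\ \le\ e^{C\varphi(x)}\,\sup\big\{\,|F|(y)\ \big|\ \varphi(y)\le T_0,\ d(x,y)\le c\,\varphi(x)\big\}
\end{equation}
for all $x\in X$, where $C$ depends only on $n$ and the type of $F$.
\end{thm}

In particular, moderate growth on $X_T$ implies moderate growth everywhere. A very weak substitute for automorphy is enough to guarantee the former.

\begin{cor}\label{cor:growth}
Let $n\ge3$, $T>T_0$, and let $\Gamma'\subset\Gamma$ have finite index. Let $F$ be a column vector with entries in $\cA(X_T)$. Suppose that for each $\gamma\in\Gamma'$ there is a matrix $\varrho(\gamma)$ such that $F(\gamma g)-\varrho(\gamma)F(g)$ has moderate growth on $X_T$. Then the extension of $F$ has moderate growth on $G$.
\end{cor}

The case of a $\Gamma'$-invariant function defined on all of $G$ is the Miatello-Wallach conjecture for $\Gamma'$. For $n=3$ it contains the theorems of \cite{MT}, without their hypotheses on growth and eigenvalues. The corollary also covers nonunitary twists, and functions that are automorphic only up to errors of moderate growth. Moreover, it identifies the automorphic forms for $\Gamma'$ with the $K$-finite, $\Zg$-finite functions on the bounded region $\Gamma'\backslash X_T$, subject to no boundary conditions. Here $T$ is independent of the level, the eigenvalue, and the $K$-type.

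When $F$ is invariant, we can dispense with $K$-finiteness instead.

\begin{thm}\label{thm:noK}
Let $n\ge3$, let $\Gamma'\subset\Gamma$ have finite index, and let $J\subset\Zg$ be an ideal of finite codimension. There are constants $T_1$ and $C$ with the following property. For $T>T_1$, every continuous $\Gamma'$-invariant function $F$ on $X_T\subset G$ that is annihilated by $J$ (as a distribution) extends uniquely to such a function on $G$, and
\begin{equation}\label{noKbound}
 |F|(x)\ \le\ e^{C\varphi(x)}\max_{\varphi(y)\le T_1}|F|(y)\,,\qquad x\in X.
\end{equation}
\end{thm}

The same bound applies to the right derivatives of a smooth $F$. Hence {\em every smooth $\Zg$-finite function on $\Gamma'\backslash G$ has uniform moderate growth}. One of the two hypotheses, $K$-finiteness or automorphy, must be kept:

\begin{prop}\label{prop:example}
There is a continuous function on $G$ that is an eigendistribution of $\Zg$ and has moderate growth on every $X_T$, but not on $G$.
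\end{prop}

The heart of the paper is a local statement: eigenfunctions continue across horospheres. Continuation theorems for overdetermined systems go back to Ehrenpreis \cite{Ehrenpreis}; see \cite{Palamodov} for removable singularities of elliptic systems with analytic coefficients. Continuation across a hypersurface is classically governed by a Levi form on the characteristic variety \cite{KK,SKK}, and Andreotti and Grauert \cite{AG} used the pseudoconcavity of cusps in the holomorphic setting. Our characteristic variety is a nilpotent cone, and we must work at its singular points, where the Levi form can degenerate. We use the tangent cone instead, together with the FBI transform and weighted estimates in the manner of Sj\"ostrand \cite{Sjostrand}. The passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:noK} uses Averbuch's idea \cite{Averbuch} that Hecke relations force moderate growth. We verify the required property of the tangent cone (Lemma~\ref{lem:cone}) only for $SL(n,\R)$, and make no claims about other groups.

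Sections~\ref{sec:equations} and~\ref{sec:cone} describe the differential equations and their characteristic variety. Section~\ref{sec:estimates} contains the key estimate and the local continuation. Theorems~\ref{thm:horoball} and~\ref{thm:main} are proved in Sections~\ref{sec:horoball} and~\ref{sec:main}. Section~\ref{sec:Hecke} proves Theorem~\ref{thm:noK} and Proposition~\ref{prop:example}. We assume $n\ge3$ throughout.

\section{Differential equations in horospherical coordinates}\label{sec:equations}

Let $\fp$ be the space of real symmetric traceless $n\times n$ matrices, and $\fk$ the space of skew-symmetric ones. We use the complex bilinear form $\ip{Y}{Y'}=\tr(YY')$, and the norm $|Y|^2=\ip{Y}{\overline Y}$ on $\fp_\C$. The metric on $X$ is normalized so that $s\mapsto\exp(sY)o$ has speed $|Y|$ for $Y\in\fp$. Open balls in $X$ are denoted $\ball(x,r)$.

Write $G=NAK$, with $N$ unit upper triangular and $A$ positive diagonal. Let $\fa^+\subset\fp$ be the set of matrices $H=\operatorname{diag}(h_1,\ldots,h_n)$ with $h_1\ge\cdots\ge h_n$. For a unit vector $H\in\fa^+$ set
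\[
 b_H(\nu a\,o)\ =\ \ip{H}{\log a}\,,\qquad \nu\in N,\ a\in A.
\]
A {\em height function} is a function $b=b_H(g^{-1}\,\cdot\,)+\text{const}$ with $g\in G$, and a closed {\em horoball} is a set $\{b\ge0\}$. Multiplying $g$ on the right by an element of $NA$, we can arrange that $go$ is any prescribed point. The map $\nu a\,o\mapsto\log a$ is $1$-Lipschitz, and hence so is $b$. From every point there is a geodesic ray along which $b$ decreases at unit speed.

Fix a unit vector $H\in\fa^+$ until the end of Section~\ref{sec:estimates}. Let $Y^0$ and $Y^+$ denote the diagonal and strictly upper triangular parts of $Y\in\fp_\C$, and put $\kappa Y=Y^+-(Y^+)^t\in\fk_\C$. We parameterize $X\cong AN$ by
\[
 tH+u\ \longmapsto\ \exp(tH+u^0)\,(I+2u^+)\,,\qquad t\in\R,\ \ u\in H^\perp\subset\fp\,,
\]
so that $b_H=t$. Matrix multiplication shows that the left-invariant vector field of $Y+\kappa Y=Y^0+2Y^+$ is given in these coordinates by $Y+m(u,Y)$. Here $m(u,Y)$ is the symmetric matrix with
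\[
 m(u,Y)^0=0\,,\qquad m(u,Y)^+=[u^+,Y^0]+2u^+Y^+.
\]
For $\theta\in\fp_\C$ define $m_u^*\theta\in\fp_\C$ by $\ip{m_u^*\theta}{Y}=\ip{\theta}{m(u,Y)}$. Note that $m_u^*H=0$.

Let $F\in\cA(U)$. The right $K$-translates of $\Zg F$ span a finite dimensional space. Arrange a basis of it as a column vector $f$, on which $K$ and $\Zg$ then act by constant matrices. Apply to $f$ the element of $\Zg$ with symbol $\tr Y^k$, ordered by Poincar\'e-Birkhoff-Witt so that the factors from $\fk$ act first. We obtain equations
\begin{equation}\label{system}
 \Delta_kf\ =\ 0\,,\qquad 2\le k\le n,
\end{equation}
on $U\cap AN$. Each $\Delta_k$ is a left-invariant matrix differential operator of order $k$ on $AN$. Its coefficients are polynomials in $u$ and do not depend on $t$. Its principal symbol at the covector $\theta\in\fp_\C$ is the scalar
\begin{equation}\label{symbol}
 \tr Z(u,\theta)^k\,,\qquad Z(u,\theta)\ =\ \theta+m_u^*\theta.
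\end{equation}
Only the lower order terms and the size of the matrices depend on $F$. Since $\Delta_2$ is elliptic, $f$ is real analytic, and this remains true if $F$ is merely assumed to be a distribution. A real analytic continuation of $f$ yields, by $K$-equivariance, a continuation of $F$ of the same type.

The next lemma expresses the convexity of horoballs.

\begin{lem}\label{lem:Q}
Let $\zeta=H+i\xi$ with $\xi\in\fp$. The bilinear form
\[
 Q(u,Y)\ =\ \ip{m_u^*\zeta+[\kappa u,\zeta]}{Y}
\]
on $H^\perp_\C$ is symmetric, and $\Re Q(u,u)=-\sum_{i,j}|h_i-h_j|\,u_{ij}^2$ for real $u$.
\end{lem}

\begin{proof}
We have $Q(u,Y)=\ip{\zeta}{m(u,Y)-[\kappa u,Y]}$. The difference $m(u,Y)-m(Y,u)$ is the symmetric part of $[u+\kappa u,Y+\kappa Y]$, which is $[\kappa u,Y]-[\kappa Y,u]$. Hence $Q$ is symmetric. The second assertion follows from $m_u^*H=0$ and $[\kappa u,H]_{ij}=-|h_i-h_j|\,u_{ij}$.
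\end{proof}

\section{Nilpotent symmetric matrices}\label{sec:cone}

The symbols (\ref{symbol}) vanish simultaneously exactly when $Z(u,\theta)$ is nilpotent. The following lemma provides small circles that stay away from the nilpotent matrices. It is false for $n=2$.

\begin{lem}\label{lem:cone}
Let $\xi\in H^\perp$ be a unit vector and $\zeta=H+i\xi$. There exist $w\in\fp_\C$ and $a_0>0$ such that
\begin{enumerate}
\item[1)] $\ip{\zeta}{w}=0$;
\item[2)] $w\in w_1+\C H$, where $(w_1)_{ij}=0$ whenever $h_i=h_j$;
\item[3)] $\zeta+\rho(\lambda w+v)$ is not nilpotent if $0<\rho<a_0$, $\lambda\in\C$, $|\lambda|=1$, $v\in\fp_\C$, and $|v|<a_0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\zeta$ is not nilpotent, take $w=0$. Otherwise let $\mathcal C$ be the tangent cone, that is, the set of limits of sequences $(\zeta_j-\zeta)/\rho_j$ with $\zeta_j\in\fp_\C$ nilpotent and $\rho_j\to0$ in $\C^*$. Property 3) holds for some $a_0$ as soon as $w\notin\mathcal C$.

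Let $\ff\subset\fp_\C$ be the space of matrices commuting with both $H$ and $\xi$. It is the complexification of a subspace of $\fp$, so $\ip{\cdot}{\cdot}$ is nondegenerate on it. We first find $w_0\notin\mathcal C$ orthogonal to $\ff+\C\zeta$.

Suppose $\zeta^2\ne0$. The equations $\tr\zeta_j^3=0$ show that $\mathcal C$ is orthogonal to $\zeta^2\in\fp_\C$. Both $\zeta$ and $\zeta^2$ are orthogonal to $\ff$, being nilpotent and commuting with it. If $\zeta^2=c\zeta+Y$ with $Y\in\ff$, it follows that $Y=0$, and then nilpotency forces $\zeta^2=0$. Hence $\zeta^2\notin\ff+\C\zeta$. We take any $w_0$ orthogonal to $\ff+\C\zeta$ but not to $\zeta^2$.

Suppose $\zeta^2=0$, so that $\xi^2=H^2$ and $\xi H=-H\xi$. Let $v_1,\ldots,v_k$ be real orthonormal eigenvectors for the positive eigenvalues $\alpha_1,\ldots,\alpha_k$ of $H$, and put $e_j=v_j+i\alpha_j^{-1}\xi v_j$. The real and imaginary parts of the $e_j$ form an orthonormal basis of $(\ker H)^\perp$, and
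\[
 \zeta=\sum_j\alpha_j\,e_je_j^t\,,\qquad e_j^te_l=0\,,\qquad e_j^t\bar e_l=2\delta_{jl}\,.
\]
Elements of $\ff$ commute with $\bar\zeta$. They therefore preserve the span of the $\bar e_j$, which is isotropic and orthogonal to $\ker H$. Consequently both choices of $w_0$ below are orthogonal to $\ff$, and they are clearly orthogonal to $\zeta$.

If $k\ge2$, take $w_0=\bar e_1\bar e_2^{\,t}+\bar e_2\bar e_1^{\,t}$. Since $\tr(\zeta+\rho Y)^4=2\rho^2\tr(\zeta Y\zeta Y)+O(\rho^3)$, the function $\tr(\zeta Y\zeta Y)$ vanishes on $\mathcal C$. Its value at $w_0$ is $32\alpha_1\alpha_2\ne0$.

If $k=1$, then $\ker H$ contains a real unit vector $v_0$ because $n\ge3$. Take $w_0=\bar e_1v_0^t+v_0\bar e_1^{\,t}$. Since $\tr(\zeta+\rho Y)^3=3\rho^2\tr(\zeta Y^2)+O(\rho^3)$, the function $\tr(\zeta Y^2)$ vanishes on $\mathcal C$. Its value at $w_0$ is $4\alpha_1\ne0$.

It remains to arrange 2). Let $\mathfrak q=\{Y\in H^\perp_\C\mid[Y,H]=0\}$. An element of $\mathfrak q$ orthogonal to $[\fk_\C,\zeta]$ commutes with $\zeta$, so it lies in $\ff$ and is orthogonal to $w_0$. By linear algebra there is therefore $S\in\fk_\C$ such that $w=w_0+[S,\zeta]$ is orthogonal to $\mathfrak q$. This is property 2), and 1) still holds. Finally, conjugating $\zeta_j$ by $\exp(-\rho_jS)$ shows that $w\in\mathcal C$ would imply $w_0\in\mathcal C$.
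\end{proof}

\section{Estimates on Gaussian Fourier transforms}\label{sec:estimates}

In the absence of periodicity we replace Fourier coefficients by a localized Fourier transform along the horospheres $t=\text{const}$. Fix $r>0$ such that the box $\{|t|<r,\,|u|<r\}$ lies in $\ball(o,1)$. Fix also $\chi\in C_c^\infty(\{|u|<r\})$ equal to $1$ for $|u|\le r/2$. Given a symmetric operator $B$ on $H^\perp_\C$ with positive definite real part, define the FBI transform
\[
 [\mathcal F^B_\tau\phi](z)\ =\ \int_{H^\perp}e^{-\tau(\frac12\ip{Bu}{u}+\ip{z}{u})}\,\phi(u)\,du\,,\qquad z\in H^\perp_\C,\ \ \tau\ge1.
\]
We use the following consequence of the FBI characterization of the analytic wave front set, which is independent of the choice of Gaussian.

\begin{thm}[{\cite[\S6]{Sjostrand}}]\label{thm:FBI}
Let $\phi$ be continuous and compactly supported. Suppose that for each unit vector $\xi\in H^\perp$ there are $B$ as above and $\eta>0$ such that $[\mathcal F^B_\tau\phi](z)=O(e^{-\eta\tau})$ uniformly for $z$ near $i\xi$. Then $\phi$ is real analytic near $0$.
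\end{thm}

We now come to the key estimate. Its content is that the rate of decay does not deteriorate as $t_*$ approaches the edge of the domain.

\begin{lem}\label{lem:key}
For each unit vector $\xi\in H^\perp$ there are $B$ and $\eta>0$, depending only on $H$ and $\xi$, with the following property. If $f$ solves a system (\ref{system}) on $\{-r<t<0,\,|u|<r\}$ and $-\eta<t_*<0$, then
\[
 \sup_{\tau\ge1}\ \sup_{|z-i\xi|\le\eta}\ e^{\eta\tau}\,\big|[\mathcal F^B_\tau(\chi f(t_*,\cdot))](z)\big|\ <\ \infty.
\]
\end{lem}

\begin{proof}
Let $\zeta=H+i\xi$, and take $Q$, $w$, $w_1$, and $a_0$ from Lemmas~\ref{lem:Q} and~\ref{lem:cone}. We will choose a small $\e\in(0,1)$, and then a small $\rho>0$. Constants implied by $O(\cdot)$ depend only on $H$ and $\xi$, while those implied by $O_\e(\cdot)$ may also depend on $\e$.

\medskip\noindent{\bf The transform.} Define $B$ by $\ip{Bu}{Y}=\e\ip{u}{Y}-Q(u,Y)$ for $u,Y\in H^\perp_\C$. Thus
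\begin{equation}\label{Bchoice}
 Bu+m_u^*\zeta+[\kappa u,\zeta]\ \in\ \e u+\C H.
\end{equation}
By Lemma~\ref{lem:Q}, $B$ is symmetric and $\Re B$ multiplies the $(i,j)$-entry of a matrix by $\e+|h_i-h_j|$. Hence
\begin{equation}\label{Binverse}
 \|(\Re B)^{-1}\|\le\e^{-1}\qquad\text{and}\qquad(\Re B)^{-1}w_1=O(1),
\end{equation}
the latter by part 2) of Lemma~\ref{lem:cone}. Put $u_z=-(\Re B)^{-1}\Re z$ and $\Phi(z)=\frac12\ip{(\Re B)^{-1}\Re z}{\Re z}$. The kernel of $\mathcal F^B_\tau$ has absolute value
\begin{equation}\label{kernel}
 \exp\big(\tau\Phi(z)-\tfrac\tau2\ip{(\Re B)(u-u_z)}{u-u_z}\big).
\end{equation}
Consider the thickened circle
\[
 \mathcal T\ =\ \{\,i\xi+\rho\lambda w_1+v\ \mid\ |\lambda|=1,\ v\in H^\perp_\C,\ |v|\le\e\rho\,\}.
\]
By (\ref{Binverse}) there is $M\ge1$, independent of $\e$ and $\rho$, such that $\Phi\le(M-1)\rho^2$ on $\mathcal T$. We require $\rho$ to be so small that
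\begin{equation}\label{rhosmall}
 M\rho^2<\min(r/4,\ \e r^2/32)\qquad\text{and}\qquad\rho\,(|w_1|+1+\sqrt M)<\e r/4.
\end{equation}

Now fix $f$ and $t_*\in(-\rho^2,0)$, and write $\hat f_\tau(t,z)=[\mathcal F^B_\tau(\chi f(t,\cdot))](z)$. As $f$ is real analytic, there is $s>0$, independent of $\tau$, such that $\hat f_\tau$ is holomorphic near
\[
 \mathcal D\ =\ \{\,-r/2\le\Re t\le t_*/2,\ \ |\Im t|\le s,\ \ |z-i\xi|\le\e r/4\,\}.
\]
By (\ref{kernel}) we have $|\hat f_\tau|\le C_fe^{\tau\Phi}$ on $\mathcal D$. Here $C_f$ denotes a constant that may depend on everything except $\tau$ and the point of $\mathcal D$.

Integration by parts shows that $\mathcal F^B_\tau$ converts
\begin{equation}\label{dictionary}
 u\ \text{ into }\ -\tau^{-1}\nabla_z\,,\qquad\tau^{-1}\nabla_u\ \text{ into }\ z-\tau^{-1}B\nabla_z\,.
\end{equation}
It therefore converts $\tau^{-k}\Delta_k$ into an operator $\hat\Delta_k$ that is a polynomial in $z$, $\tau^{-1}\partial_t$, $\tau^{-1}\nabla_z$, and $\tau^{-1}$. The function $\Delta_k(\chi f)$ is supported in $|u|\ge r/2$, whereas $|u_z|\le r/4$ on $\mathcal D$. So (\ref{kernel}) gives
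\begin{equation}\label{error}
 |\hat\Delta_k\hat f_\tau|\ \le\ C_f\,e^{\tau(\Phi-\e r^2/32)}\qquad\text{on }\mathcal D.
\end{equation}

\medskip\noindent{\bf A barrier.} For $z_*\in\mathcal T$ define the $C^1$ function
\[
 \Psi(t,z)=\Phi(z)+\e^{-1}|z-z_*|^2-\tfrac12\Re t+L\max(\Re t-t_*,0)^2+L(\Im t)^2,
\]
where $L\min(t_*^2/4,s^2)>M\rho^2$. Then $\Psi\ge\Phi$ on $\mathcal D$, and (\ref{rhosmall}) shows that $\Psi-\Phi>M\rho^2$ on $\partial\mathcal D$. We claim that for all large $\tau$ and all $z_*\in\mathcal T$,
\begin{equation}\label{claim}
 |\hat f_\tau|\,e^{-\tau\Psi}\ \le\ e^{-\tau M\rho^2}\qquad\text{on }\mathcal D.
\end{equation}

Suppose this fails for sequences $\tau_j\to\infty$ and $z_{*,j}\in\mathcal T$, and let $(t_j,z_j)$ maximize the left-hand side. Pass to a subsequence along which $z_{*,j}\to z_*$ and $(t_j,z_j)\to(t_0,z_0)$. Since $|\hat f_\tau|\le C_fe^{\tau\Phi}$, we have $\Psi-\Phi\le M\rho^2$ at $(t_0,z_0)$. This point is therefore interior to $\mathcal D$, and
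\begin{equation}\label{close}
 |z_0-z_*|\ \le\ \rho\sqrt{M\e}\,.
\end{equation}
Write the differential of $\Psi$ at $(t_0,z_0)$ as $(t',z')\mapsto\Re(\sigma t'-\ip{u_0}{z'})$. Explicitly,
\begin{equation}\label{gradient}
 \Re\sigma\ \ge\ -\tfrac12\qquad\text{and}\qquad u_0\ =\ u_{z_0}-2\e^{-1}\,\overline{(z_0-z_*)}\ \in\ H^\perp_\C.
\end{equation}

By maximality, the holomorphic functions
\[
 g_j(t',z')\ =\ \hat f_{\tau_j}(t_j+t'/\tau_j,\ z_j+z'/\tau_j)\,\big/\,|\hat f_{\tau_j}(t_j,z_j)|
\]
satisfy $|g_j|\le(1+o(1))\,|e^{\sigma t'-\ip{u_0}{z'}}|$ uniformly on compact sets. By the theorems of Montel and Liouville, a subsequence converges with all derivatives to $e^{\sigma t'-\ip{u_0}{z'}}$ times a constant unit vector. The denominator of $g_j$ is at least $e^{\tau_j(\Phi(z_j)-M\rho^2)}$. By (\ref{rhosmall}), the right-hand side of (\ref{error}) is negligible compared to it. Passing to the limit in (\ref{error}), and using (\ref{symbol}) and (\ref{dictionary}), we find that $\tr Z^k=0$ for $2\le k\le n$, where
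\[
 Z\ =\ Z(u_0,\theta)\,,\qquad\theta\ =\ \sigma H+z_0+Bu_0\,.
\]
Thus $Z$ is nilpotent.

\medskip\noindent{\bf Locating $Z$.} By (\ref{Binverse}), (\ref{close}), and (\ref{gradient}), there is $\lambda$ with $|\lambda|=1$ such that
\begin{equation}\label{sizes}
 z_0=i\xi+\rho\lambda w_1+O(\rho\sqrt\e)\qquad\text{and}\qquad\e u_0=O(\rho\sqrt\e).
\end{equation}
In particular $u_0=O_\e(\rho)$. Since $m_{u_0}^*H=0$, it follows that $Z=\sigma H+i\xi+O_\e(\rho)$. The equation $\tr Z^2=0$ now gives $\sigma=\pm1+O_\e(\rho)$, and for small $\rho$ the sign is $+$ by (\ref{gradient}). Hence both $\theta$ and $Z$ equal $\zeta+O_\e(\rho)$.

The matrix $Z'=e^{\kappa u_0}Ze^{-\kappa u_0}\in\fp_\C$ is also nilpotent, and $Z'=\zeta+O_\e(\rho)$. By (\ref{Bchoice}) and (\ref{sizes}),
\[
\begin{aligned}
 Z'\ &=\ \sigma H+z_0+Bu_0+m_{u_0}^*\zeta+[\kappa u_0,\zeta]+O_\e(\rho^2)\\
 &=\ \zeta+\rho\lambda w+c'H+O(\rho\sqrt\e)+O_\e(\rho^2)
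\end{aligned}
\]
for some $c'\in\C$. Pair this identity with $\zeta$. We have $\ip{\zeta}{w}=0$ and $\ip{\zeta}{H}=1$, while $\tr Z'^2=\tr\zeta^2=0$ gives $2\ip{\zeta}{Z'-\zeta}=-\tr(Z'-\zeta)^2=O_\e(\rho^2)$. Therefore $c'=O(\rho\sqrt\e)+O_\e(\rho^2)$, and
\[
 Z'\ =\ \zeta+\rho\,\big(\lambda w+O(\sqrt\e)+O_\e(\rho)\big).
\]
Choosing first $\e$ and then $\rho$ sufficiently small contradicts part 3) of Lemma~\ref{lem:cone}. These choices do not depend on $f$ or $t_*$. This proves (\ref{claim}).

\medskip\noindent{\bf Filling in the circle.} Since $\Psi(t_*,z_*)\le(M-\frac12)\rho^2$, (\ref{claim}) shows that $|\hat f_\tau(t_*,\cdot)|\le e^{-\tau\rho^2/2}$ on $\mathcal T$ for large $\tau$. If $|z-i\xi|\le\e\rho$, the disc $\{z+\rho\lambda w_1\mid|\lambda|\le1\}$ has its boundary in $\mathcal T$. By the maximum principle the same bound holds at $z$. The lemma follows with $\eta=\min(\e\rho,\rho^2/2)$.
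\end{proof}

\begin{lem}\label{lem:local}
There is $\delta_H\in(0,1)$, depending only on $H$, such that every $F\in\cA(\ball(o,1)\cap\{b_H<0\})$ agrees on $\ball(o,\delta_H)\cap\{b_H<0\}$ with an element of $\cA(\ball(o,\delta_H))$ of the same type.
\end{lem}

\begin{proof}
Cover the unit sphere of $H^\perp$ by finitely many balls $|\xi-\xi_j|<\eta_j$, where $B_j$ and $\eta_j$ are attached to $\xi_j$ by Lemma~\ref{lem:key}. Let $E$ be the Banach space of continuous functions $\phi$ supported in $\operatorname{supp}\chi$ for which
\[
 \|\phi\|\ =\ \sup|\phi|\ +\ \max_j\ \sup_{\tau\ge1}\ \sup_{|z-i\xi_j|\le\eta_j}e^{\eta_j\tau}\,|[\mathcal F^{B_j}_\tau\phi](z)|
\]
is finite. Let $E_l$ consist of those $\phi\in E$ that agree for $|u|<1/l$ with a holomorphic function bounded by $l$ on the complex ball of radius $1/l$. These sets are closed, convex, and symmetric, and they cover $E$ by Theorem~\ref{thm:FBI}. By Baire's theorem one of them is a neighborhood of $0$. Thus all $\phi\in E$ continue holomorphically to a complex ball $|u|<r_1$, where $r_1\le r/2$ depends only on $H$.

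Let $f$ be the vector attached to $F$. Both $f$ and $\partial_tf$ solve (\ref{system}). By Lemma~\ref{lem:key}, $f(t_*,\cdot)$ and $\partial_tf(t_*,\cdot)$ are therefore holomorphic on $|u|<r_1$ whenever $-\min_j\eta_j<t_*<0$.

We finish with the Cauchy-Kovalevskaya argument. Since $Z(u,H)=H$, the equation $\Delta_2f=0$ reads $\partial_t^2f=A_1\partial_tf+A_2f$. Here $A_j$ is an operator in $u$ of order at most $j$ with polynomial coefficients, whose terms of order $j$ are scalar and depend only on $H$. The functions $f_l=\partial_t^lf(t_*,\cdot)$ thus satisfy $f_{l+2}=A_1f_{l+1}+A_2f_l$. For $0\le l\le m$, let $S_l$ be the supremum of $|f_l|$ on the complex ball of radius $r_1(\frac12-\frac{l}{4m})$. Once $m$ is large enough to absorb the lower order terms, Cauchy's inequalities give
\[
 S_{l+2}\ \le\ C_0m\,S_{l+1}+(C_0m)^2S_l\,,
\]
where $C_0\ge1$ depends only on $H$. Hence $S_m\le(2C_0m)^m\max(S_0,S_1)$, and the last factor is bounded in $m$. So the Taylor series $\sum f_m(u)(t-t_*)^m/m!$ converges for $|t-t_*|<1/(2eC_0)$ and $|u|<r_1/4$. Taking $t_*$ close to $0$, we have continued $f$ to the box $|t|<\min(r,1/(4eC_0))$, $|u|<r_1/4$. This box contains a ball about $o$ that depends only on $H$.
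\end{proof}

\section{Proof of Theorem~\ref{thm:horoball}}\label{sec:horoball}

We patch the local continuations together along the level sets of any function that is well approximated by height functions. Theorem~\ref{thm:horoball} is the case of the next lemma in which $\psi$ is itself a height function and $T=T_0=0$.

\begin{lem}\label{lem:patch}
There is $\delta>0$, depending only on $n$, with the following property. Let $\psi:X\to\R$ be continuous and $T_0\in\R$. Suppose that for each $x$ with $\psi(x)\ge T_0-1$ there is a height function $b_x$ such that
\begin{equation}\label{approx}
 |\psi(y)-b_x(y)|\ \le\ \tfrac{\delta}{40}\,d(x,y)^2\qquad\text{for }\ d(x,y)\le2.
\end{equation}

1) If $T\ge T_0$, every $F\in\cA(\{\psi<T\})$ extends uniquely to an element of $\cA(X)$, and the extension has the same type.

2) If $F\in\cA(X)$ and $\psi(x)\ge T_0$, then
\[
 |F|(x)\ \le\ C\,\sup\{\,|F|(y)\mid d(x,y)\le2,\ \psi(y)\le\psi(x)-\delta/5\,\},
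\]
where $C\ge1$ depends only on $n$ and the type of $F$.
\end{lem}

\begin{proof}
By compactness there are finitely many unit vectors $H_i\in\fa^+$ such that every unit vector of $\fa^+$ is within $\delta_i/200$ of some $H_i$, where $\delta_i=\delta_{H_i}$. Put $\delta=\min_i\delta_i/10$. If $\psi(y)\ge T_0-1$, let $y_s$ be the geodesic ray from $y$ along which $b_y$ decreases at unit speed. By (\ref{approx}),
\begin{equation}\label{descent}
 \psi(y_s)\ \le\ \psi(y)-s/2\qquad\text{for }\ 0\le s\le1.
\end{equation}

Let $F\in\cA(\{\psi<T\})$ and $\psi(x)=T$. Write $b_x=T+b_H(g^{-1}\,\cdot\,)$ with $x=go$. Choose $i$ with $|H-H_i|\le\delta_i/200$, and set $b=b_{H_i}(g^{-1}\,\cdot\,)$. Then
\begin{equation}\label{flat}
 |\psi-T-b|\ \le\ \delta_i/50\qquad\text{on }\ \ball(x,2).
\end{equation}
Put $x'=g\exp(-\delta_iH_i/25)\,o$ and $U=\ball(x',1)\cap\{b<-\delta_i/25\}$. This set is a left translate of the domain in Lemma~\ref{lem:local} for $H_i$. By (\ref{flat}),
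\begin{equation}\label{Uinside}
 U\ \subset\ \ball(x,2)\cap\{\psi<T-\delta/5\}.
\end{equation}
Lemma~\ref{lem:local} therefore gives $F_x\in\cA(\ball(x,\delta_i/2))$ that agrees with $F$ where $b<-\delta_i/25$.

In fact $F_x=F$ on all of $\ball(x,2\delta)\cap\{\psi<T\}$. To see this, let $y$ be a point of this set. Then $\psi(y)\ge T_0-1$ by (\ref{flat}). By (\ref{descent}), the path $y_s$, $0\le s\le\delta_i/5$, stays in the domains of both functions. At its endpoint $b<-\delta_i/10+\delta_i/50<-\delta_i/25$. The two functions thus agree near the endpoint, and by analyticity they agree near $y$.

Suppose $\psi(x_1)=\psi(x_2)=T$ and that $\ball(x_1,\delta)$ meets $\ball(x_2,\delta)$. The convex set $\ball(x_1,2\delta)\cap\ball(x_2,2\delta)$ contains $x_1$, so it meets $\{\psi<T\}$ by (\ref{descent}). Hence $F_{x_1}=F_{x_2}$ on it. Thus $F$ extends to the union of $\{\psi<T\}$ and the balls $\ball(x,\delta)$ with $\psi(x)=T$. By (\ref{descent}) again, this union contains $\{\psi<T+\delta/2\}$. Repeating the argument proves 1), since uniqueness follows from analyticity.

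For 2), take $T=\psi(x)$ in the construction above. By elliptic regularity, the elements of $\cA(U)$ of a fixed type form a Fr\'echet space under locally uniform convergence. The linear map $F|_U\mapsto F_x$ is defined on this whole space, and it has closed graph by uniqueness of analytic continuation. Hence $|F|(x)\le C\sup_U|F|$. Up to left translation the pair $(U,x)$ depends only on $i$, so $C$ can be chosen independently of $x$. Now apply (\ref{Uinside}).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We recall the reduction theory of Stuhler and Grayson \cite{Stuhler,Grayson}. A point $x=gK$ gives $\Z^n$ the Euclidean norm $v\mapsto|vg|$. The {\em slope} of a Euclidean lattice is the logarithm of its covolume divided by its rank. The lattice is {\em semistable} if no nonzero sublattice has smaller slope.

Let $c_x$ be the greatest convex function on $[0,n]$ lying below all the points $(\operatorname{rank}L,\,\log\operatorname{covol}L)$ for sublattices $L\subset\Z^n$, including $(0,0)$. Write
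\[
 c_x(k)=\mu_{n-k+1}+\cdots+\mu_n\,,\qquad\mu(x)=\operatorname{diag}(\mu_1,\ldots,\mu_n)\in\fa^+.
\]
By definition $\varphi(x)=|\mu(x)|$. We use two standard facts.
\begin{enumerate}
\item[a)] The vertices of the graph of $c_x$ come from a unique flag of primitive sublattices, the {\em canonical flag}. Its successive quotients are semistable.
\item[b)] Let $L$ be primitive of rank $k$, with $0<k<n$. Define its {\em gap} to be the least slope of a nonzero sublattice of $\Z^n/L$, minus the greatest slope of a nonzero torsion-free quotient of $L$. Then $L$ belongs to the canonical flag if and only if its gap is positive. In that case the gap equals $\mu_{n-k}-\mu_{n-k+1}$.
\end{enumerate}

Let $L_k\subset\Z^n$ be the span of the last $k$ standard basis vectors. Semistable lattices of a given rank and covolume form a compact set, by Mahler's criterion. It follows from a) that every point is $\Gamma$-equivalent to a {\em reduced} point, by which we mean a point
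\begin{equation}\label{reduced}
 x=\nu a\,o\,,\qquad\nu\in N,\quad|\nu_{ij}|\le\tfrac12\ \text{ for }i<j,\qquad\log a=\mu(x)+O_n(1),
\end{equation}
whose canonical flag consists of some of the $L_k$. In particular each $X_T$ is relatively compact modulo $\Gamma$.

\begin{lem}\label{lem:depth}
The function $\varphi$ is Lipschitz, and $b_H\le\varphi$ for every unit vector $H\in\fa^+$. If $x$ is reduced, $\varphi(x)>0$, and $H=\mu(x)/\varphi(x)$, then
\[
 0\ \le\ \varphi(y)-b_H(y)\ \le\ C_n\,d(x,y)^2/\varphi(x)\qquad\text{for all }y\in X,
\]
where $C_n$ depends only on $n$.
\end{lem}

\begin{proof}
Let $R=d(x,y)$. The norms attached to $x$ and $y$ differ by a factor of at most $e^R$, so the slope of any subquotient of $\Z^n$ changes by at most $R$. Hence $|c_y(k)-c_x(k)|\le kR$ and $\mu(y)=\mu(x)+O_n(R)$. In particular $\varphi$ is Lipschitz.

For $y=\nu a\,o$, the logarithm of the covolume of $L_k$ is $\ell_y(k)=\log(a_{n-k+1}\cdots a_n)$. Partial summation gives
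\begin{equation}\label{abel}
 \ip{H}{\mu(y)}-b_H(y)\ =\ \sum_{k=1}^{n-1}(h_{n-k}-h_{n-k+1})\,\big(\ell_y(k)-c_y(k)\big).
\end{equation}
All terms are nonnegative, so $b_H(y)\le\ip{H}{\mu(y)}\le\varphi(y)$.

Now let $x$ be reduced and $H=\mu(x)/\varphi(x)$. The $k$th term of (\ref{abel}) vanishes unless $L_k$ is in the canonical flag at $x$. It also vanishes if the gap of $L_k$ at $x$ exceeds $2R$, since by b) $L_k$ is then in the canonical flag at $y$. In the remaining case the first factor is at most $2R/\varphi(x)$. The second is at most $2kR$, because $\ell_x(k)=c_x(k)$. So (\ref{abel}) is $O_n(R^2/\varphi(x))$. Finally,
\[
 \varphi(y)\ \le\ \frac{\varphi(x)^2+\varphi(y)^2}{2\varphi(x)}\ =\ \ip{H}{\mu(y)}+\frac{|\mu(y)-\mu(x)|^2}{2\varphi(x)}\,,
\]
and the last term is also $O_n(R^2/\varphi(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:depth} and $\Gamma$-invariance, $\psi=\varphi$ satisfies (\ref{approx}) with $T_0=1+40C_n/\delta$. Part 1) of Lemma~\ref{lem:patch} gives the extension. The bound (\ref{mainbound}) is trivial if $\varphi(x)\le T_0$. Otherwise, apply part 2) repeatedly until the set $\{\varphi\le T_0\}$ is reached. This takes at most $(1+5/\delta)\varphi(x)$ steps. Each step moves a distance of at most $2$ and costs a fixed factor.
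\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Write $\{\varphi\le T_0\}=\Gamma'\Omega$ with $\Omega$ compact, and fix a finite symmetric generating set of $\Gamma'$. By hypothesis there is $C$ such that
\[
 |F|(\gamma x)\ \le\ C\,|F|(x)+Ce^{Cd(o,x)}
\]
for every generator $\gamma$ and every $x\in X_T$. If $y\in\gamma\Omega$ and $\gamma$ has word length $l$, induction on $l$ gives $|F|(y)\le e^{O(l+1)}$. The theorem of Lubotzky, Mozes, and Raghunathan \cite{LMR} states that $l=O(1+d(o,\gamma o))$, since $n\ge3$. Thus $F$ has moderate growth on $\{\varphi\le T_0\}$. As $\varphi(x)=O(1+d(o,x))$, the corollary follows from (\ref{mainbound}).
\end{proof}

\section{Hecke operators}\label{sec:Hecke}

The constant $C$ in (\ref{mainbound}) depends on the $K$-types of $F$. For invariant functions we remove this dependence with a recursion of the kind used by Averbuch \cite{Averbuch}. The point is that a single Hecke relation holds on all $K$-types at once.

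\begin{proof}[Proof of Theorem~\ref{thm:noK}]
By the congruence subgroup property \cite{BLS,Mennicke}, $\Gamma'$ contains a principal congruence subgroup $\Gamma(q)$. Let $V$ be the $(\mathfrak g,K)$-module of all $\Gamma(q)$-invariant elements of $\cA(X)$ annihilated by $J$. By Corollary~\ref{cor:growth} it consists of automorphic forms. Each of its $K$-isotypic subspaces is therefore finite dimensional, by Harish-Chandra's theorem \cite[1.7]{BJ}. A module with this property that is annihilated by $J$ is finitely generated \cite[\S4.2]{Wallach}. Hence $\operatorname{End}_{(\mathfrak g,K)}(V)$ is finite dimensional. We first prove (\ref{noKbound}) for $F\in V$.

Fix a prime $p\equiv1\pmod q$. For $0<k<n$ define
\[
 [\mathcal H_kF](g)\ =\ \sum_\alpha F(p^{-k/n}\alpha g).
\]
The sum is over the sublattices $\Z^n\alpha\subset\Z^n$ of index $p^k$ that contain $p\Z^n$, each represented by a matrix $\alpha\equiv I\pmod q$ of determinant $p^k$. The $\mathcal H_k$ are endomorphisms of the module $V$. So there is $D\ge1$ such that each of them satisfies a monic polynomial of degree $D$ on $V$.

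The power $\mathcal H_k^i$ is a similar sum, with nonnegative multiplicities, over sublattices of index $p^{ki}$ that contain $p^i\Z^n$. Let $\beta$ be the diagonal matrix whose first $k$ entries are $p$ and whose other entries are $1$. The sublattice $\Z^n\beta^D$ occurs in $\mathcal H_k^D$. Evaluate the polynomial relation at $p^{kD/n}\beta^{-D}g$, and solve for the corresponding term $F(g)$. We may do this for every left $\Gamma$-translate of $F$, since these lie in $V$. Writing $\|F\|(x)=\max_{\gamma\in\Gamma}|F|(\gamma x)$, we obtain
\begin{equation}\label{recursion}
 \|F\|(x)\ \le\ C_1\max_\alpha\|F\|(x_\alpha)\,,\qquad x_\alpha=p^{k(D-i)/n}\alpha\beta^{-D}x\,,
\end{equation}
with $C_1$ independent of $F\in V$. Here $\Z^n\alpha$ runs over the finitely many sublattices other than $\Z^n\beta^D$ that occur in some $\mathcal H_k^i$, $0\le i\le D$. As $\|F\|$ is $\Gamma$-invariant, we may now take each $\alpha$ upper triangular. Its diagonal entries are then $p^{e_1},\ldots,p^{e_n}$, with $0\le e_l\le i$ and $\sum_le_l=ki$.

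Let $x$ be reduced with $\varphi(x)>0$, and put $H=\mu(x)/\varphi(x)$. Choose $k$ with $h_k-h_{k+1}\ge n^{-3/2}$. Partial summation gives
\[
 b_H(x_\alpha)-b_H(x)\ =\ \log p\,\sum_{m=1}^{n-1}(h_m-h_{m+1})\,\Big(e_1+\cdots+e_m-\frac{mki}{n}-D\omega_m\Big),
\]
where $\omega_m=\min(m,k)-mk/n>0$. Since $e_1+\cdots+e_m\le i\min(m,k)$, the last factor is at most $(i-D)\omega_m\le0$.

For $m=k$ this factor is at most $-\frac12$. If $i<D$, this holds because $\omega_k\ge\frac12$. If $i=D$, the factor is the integer $e_1+\cdots+e_k-kD$. Were it zero, we would have $e_{k+1}=\cdots=e_n=0$. Then $\Z^n\alpha$ would contain $L_{n-k}+p^D\Z^n=\Z^n\beta^D$ and have the same index, which is excluded.

Because $\alpha$ is upper triangular, (\ref{reduced}) shows that $d(x,x_\alpha)$ is bounded independently of $x$. Lemma~\ref{lem:depth} therefore gives $T_1\ge T_0$ such that
\[
 \varphi(x_\alpha)\ \le\ \varphi(x)-\tfrac14n^{-3/2}\log p\qquad\text{whenever }\ \varphi(x)\ge T_1.
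\]
Iterating (\ref{recursion}) proves (\ref{noKbound}) for all $F\in V$, with one constant $C$.

Now let $F$ be as in the theorem. Convolve it on the right with a $K$-finite approximate identity on $K$. This gives $\Gamma'$-invariant functions $F_j\in\cA(X_T)$, annihilated by $J$, that converge to $F$ locally uniformly. The convergence is uniform on $\{\varphi\le T_1\}$, which is compact modulo $\Gamma'$. By Theorem~\ref{thm:main}, each $F_j$ extends to a $\Gamma'$-invariant element of $V$. Applying (\ref{noKbound}) to the differences shows that these extensions converge locally uniformly on $G$. The limit is the desired extension, and it satisfies (\ref{noKbound}). It is unique because its $K$-isotypic components are real analytic.
\end{proof}

We close by showing that the invariance in Theorem~\ref{thm:noK} cannot be replaced by a growth bound on the thick part.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
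Let $\pi$ be an infinite dimensional irreducible unitary representation of $G$. Its matrix coefficients vanish at infinity \cite{HM}, so no nonzero vector is fixed by the root subgroup $\{I+uE_{n1}\mid u\in\R\}$. Hence there are $c>0$ and a unit vector $v$ whose spectral measure for this subgroup is supported in $\{c\le|\xi|\le2c\}$. Put
\[
 \phi(g)=(\pi(g)v,v)\,,\qquad a_s=\operatorname{diag}(e^s,1,\ldots,1,e^{-s})\,,
\]
and let $b=\sqrt2\,b_H$ with $H=2^{-1/2}\operatorname{diag}(1,0,\ldots,0,-1)$.

We claim that $\phi(a_{-s}ga_s)\to0$ as $s\to\infty$, uniformly for $g$ in compact subsets of $\{b\le-1\}$. If not, then since $\phi$ vanishes at infinity there are $s_j\to\infty$ and $g_j\to g\in\{b\le-1\}$ such that $a_{-s_j}g_ja_{s_j}\to g'$ and $\phi(g')\ne0$. For the partition $(1,n-2,1)$, the matrix $g$ must be block upper triangular, and $g'$ must be block lower triangular with the same diagonal blocks. So conjugation by $g'$ multiplies $E_{n1}$ by $g_{nn}/g_{11}$, which has absolute value $e^{-b(g)}>2$. The spectral supports of $\pi(g')v$ and $v$ are then disjoint. Thus $\phi(g')=0$, a contradiction.

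Define $c_j=e^{j^2}+1+\sum_{i<j}c_i$ and $F_j(g)=\phi(a_{-s_j-j}\,g\,a_{s_j})$ for $j\ge1$. Since $b(a_{-j}g)=b(g)-2j$, the claim allows us to choose $s_j$ so large that
\[
 c_j|F_j(g)|\ \le\ 2^{-j}\qquad\text{whenever }\ b(g)\le2j-1\ \text{ and }\ \|g\|\le2^jc_j\,,
\]
where $\|g\|$ is the operator norm. The series $F=\sum_jc_jF_j$ converges locally uniformly. Its terms are matrix coefficients of $\pi$, so $F$ is an eigendistribution of $\Zg$.

As $|F_j|\le1$, we have $c_j|F_j(g)|\le2^{-j}\|g\|$ whenever $b(g)\le2j-1$. Since $b\le\sqrt2\,T$ on $X_T$ by Lemma~\ref{lem:depth}, it follows that $F(g)=O_T(\|g\|)$ on $X_T$. On the other hand $F_j(a_j)=1$, so $|F(a_j)|\ge e^{j^2}$ while $\|a_j\|=e^j$.
\end{proof}

\end{document}
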